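\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
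\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\QuOp}{QuOp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Free Field Realization of Conformal Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conformal net $\A$, restricted to the real line, embeds into the tensor product of finitely many $\U(1)$-current nets with a completely rational net. The embedding preserves the vacuum, the translations and the dilations. It identifies the stress-energy tensors up to a background charge, which vanishes exactly when $\A$ is strongly additive. It follows that every strongly additive conformal net is the fixed point net of a completely rational net under quantum operations, and that its central charge is rational.

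We also prove that the dual net of a conformal net is always diffeomorphism covariant, and that for $1<c<3/2$ the Virasoro net is the only conformal net with central charge $c$ which is not completely rational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the operator algebraic approach, a unitary chiral Conformal Field Theory is a \emph{conformal net}: a local and diffeomorphism covariant assignment of von Neumann algebras $\A(I)$ to the intervals $I$ of the circle. The \emph{completely rational} nets of \cite{KLM01} have a rich structure theory, based on modular tensor categories. They include all nets with central charge $c<1$, which are classified in \cite{KL04}. For $c=1$ there are classification results under additional assumptions \cite{Car04}, \cite{Xu05}, and recent counterparts for vertex operator algebras \cite{CGG26}, \cite{GR26}. For $c>1$, to our knowledge, no structure theorem covers the nets that are not completely rational.

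The familiar non-rational nets are subtheories of simpler theories, and this happens in two ways. The first is as conformal subnets, for instance orbifolds and cosets. Extending the finite index analysis of \cite{Bis17}, Bischoff, Del Vecchio and Giorgetti \cite{BDG23} showed that every irreducible conformal subnet consists of the fixed points under a set of \emph{quantum operations} on the ambient net. This describes what lies below a given net. It leaves open which nets lie below a rational one. The second way is through a \emph{background charge}. If $J$ is the $\U(1)$-current, then $\frac12{:}J^2{:}+Q\,\partial J$ is a stress-energy tensor with central charge $c=1+12Q^2$. Buchholz and Schulz-Mirbach \cite{BS90} used it to embed the Virasoro net $\Vir_c$, $c>1$, into the $\U(1)$-current net $\A_\RR$. Their embedding exists only on the real line, and $\Vir_c$ fails to be strongly additive.

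In this work we show that these two mechanisms account for all conformal nets.

Our first main result (Theorem \ref{main}) says that an arbitrary conformal net $\A$ embeds, on the real line, into $\A_\RR^{\otimes r}\otimes\C$, where $\C$ is completely rational. The stress-energy tensor of $\A$ is mapped to that of the larger net, modified by a background charge $Q\in\RR^r$. In particular,
\[
c_\A=r+12|Q|^2+c_\C .
\]
In our construction $Q=0$ if and only if $\A$ is strongly additive, and then the embedding extends to the circle. Hence every strongly additive conformal net is a generalized orbifold of a completely rational net (Theorem \ref{orbifold}), and its central charge is a rational number (Corollary \ref{rationalc}). We also obtain that the dual net of every conformal net is diffeomorphism covariant and split (Corollary \ref{dualnet}). This was asked in \cite{Wei05} and \cite{Tan18}, where it is stated as open even for the Virasoro nets.

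Our second main result (Theorem \ref{smallc}) is a classification beyond $c=1$. A conformal net with $1<c<3/2$ is either completely rational or isomorphic to $\Vir_c$. So there is exactly one conformal net for each irrational $c$ in this range. The bound $3/2$ is optimal.

The proof is an instance of spontaneous breaking of scale invariance. In Sections \ref{sec:energy} and \ref{sec:ground} we construct, for a strongly additive net which is not completely rational, a ground state different from the vacuum that satisfies linear energy bounds. In Section \ref{sec:dual} we pass to the dual net in this state. By a theorem of Guido, Longo and Wiesbrock \cite{GLW98}, it carries a new action of the M\"obius group. Under this action the old stress-energy tensor decomposes into a new stress-energy tensor, a current and the derivative of a current. The currents split off as a tensor factor, the central charge of the remaining factor drops by at least one, and we can iterate.

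The dual net of a ground state was introduced by Tanimoto \cite{Tan18}, who also produced ground states on $\Vir_c$ by shifting the current in the embedding of \cite{BS90}. Section \ref{sec:dual} can be read as a converse to his construction. The idea that a free field realization should come from the low energy theory in a non-trivial vacuum appears, at a heuristic level and for non-unitary vertex algebras, in the work of Beem, Meneghelli and Rastelli \cite{BMR19}.

\section{Conformal nets and the stress-energy tensor}\label{sec:prelim}

We use the terminology of \cite[Section 2]{BDG23}. A \textbf{M\"obius covariant net} $(\A,U,\Omega)$ is an isotonous and local family of von Neumann algebras $\A(I)$ on a separable Hilbert space $\Hil$, indexed by the proper open intervals of $S^1$. It is covariant under a positive energy representation $U$ of $\PSL(2,\RR)$, whose invariant unit vector $\Omega$ is cyclic and unique up to a phase. It is a \textbf{conformal net} if $U$ extends to a strongly continuous projective representation of $\Diff_+(S^1)$ which acts covariantly, with $U(\gamma)\in\A(I)$ for $\gamma$ supported in $I$. We write $\omega=(\Omega,\,\cdot\,\Omega)$.

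We use freely the Reeh--Schlieder and Bisognano--Wichmann theorems, Haag duality $\A(I)'=\A(I')$, additivity, outer regularity $\A(I)=\bigcap_{\tilde I\supset\bar I}\A(\tilde I)$, and the fact that only scalars are localized at a point, see, e.g., \cite[Chapter 3]{CKLW18}. Conformal nets have the split property \cite{MTW18}. A M\"obius covariant subnet of a conformal net is a conformal net on its own vacuum Hilbert space, and the extension of $U$ to $\Diff_+(S^1)$ is unique \cite[Theorems 6.2.31 and 6.1.9]{Wei05}.

\begin{defi}
A net is \textbf{strongly additive} if $\A(I)=\A(I_1)\vee\A(I_2)$ whenever $I_1,I_2$ arise by removing a point from $I$. A conformal net is \textbf{completely rational} if it is strongly additive and the subfactor $\A(E)\subset\A(E')'$ has finite index, where $E$ is a union of two intervals with disjoint closures. We count the trivial net, the only one with $c=0$, as completely rational.
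\end{defi}

Let $\theta$ be the angle on $S^1$, and identify $S^1$ with $\RR\cup\{\infty\}$ through $u=\tan(\theta/2)$. A prime on a function denotes the derivative in $u$. Test functions and vector fields are real and smooth. Let $\fA$ be the union of the algebras $\A(I)$ over the bounded intervals $I\subset\RR$. We denote by $L_0$ and $P$ the generators of rotations and translations, by $\tau_t=\Ad e^{itP}$ the translation automorphisms, and by $\delta_\lambda=\Ad D(\lambda)$ the automorphism given by the dilation $u\mapsto\lambda u$. Since only scalars are localized at $0$,
\begin{equation}\label{scaling}
\delta_\lambda(x)\to\omega(x)1\quad\text{ultraweakly as }\lambda\to0,\qquad x\in\fA.
\end{equation}

A conformal net with central charge $c$ has a \textbf{stress-energy tensor} $T$, see \cite[Section 3]{FH05} and \cite[Section 3.2]{CKLW18}. For a vector field $v$, the self-adjoint operator $T(v)$ generates the action of the flow of $v$, has zero vacuum expectation, and is affiliated with $\A(I)$ if $\supp v\subset I$. The space $\D=C^\infty(L_0)$ is a core for it. On $D(L_0)$ it depends linearly on $v$ and satisfies $\|T(v)\xi\|\le C\|v\|_{C^3}\|(L_0+1)\xi\|$. We have $L_0=T(\partial_\theta)$, $P=T(\partial_u)$ and $2L_0-P=T(u^2\partial_u)\geq0$. For $f\in C_c^\infty(\RR)$ we abbreviate $T(f)=T(f\partial_u)$. Then
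\begin{equation}\label{virrel}
[T(f),T(g)]=iT(fg'-f'g)-\frac{ic}{24\pi}\int fg'''\,du .
\end{equation}

The operators $U(\gamma)T(v)U(\gamma)^*$ and $T(\gamma_*v)$ differ by a scalar, given by the Schwarzian derivative of $\gamma$ \cite{FH05}. For strictly positive vector fields $v=w\partial_\theta$, an integration by parts puts this transformation law in the form
\begin{equation}\label{Hcov}
U(\gamma)H(v)U(\gamma)^*=H(\gamma_*v),\qquad H(v):=T(v)+\frac{c}{48\pi}\int_0^{2\pi}\Big(\frac{(\partial_\theta w)^2}{w}-w\Big)d\theta .
\end{equation}
Note that $H(\partial_\theta)=L_0-c/24$ and $H(tv)=tH(v)$ for $t>0$. Two strictly positive vector fields are conjugate if their flows have the same period. Hence $H(v)$ is bounded below and has domain $D(L_0)$. Since $(\partial_\theta w)^2\le2\|\partial_\theta^2w\|_\infty w$, we get
\begin{equation}\label{QEI}
|H(v)-T(v)|\le C\|v\|_{C^2}\quad(v>0),\qquad T(v)\geq-C\|v\|_{C^2}\quad(v\geq0).
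\end{equation}
The second estimate is a weak form of the energy inequality of \cite{FH05}. If $g\in C_c^\infty(\RR)$, $g>-1$, and $v=\partial_u$ near $\supp g$, a change of variable gives
\begin{equation}\label{Hpert}
H(v+g\partial_u)=H(v)+T(g)+\frac{c}{48\pi}\int\frac{g'^2}{1+g}\,du .
\end{equation}

We need the commutator theorem with an explicit constant.

\begin{lem}\label{commthm}
Let $N\geq1$ be self-adjoint, and let $Z$ be a symmetric operator defined on a core of $N$ which is invariant under $e^{itN}$. Assume that $\pm Z\le aN$ and $\pm(e^{itN}Ze^{-itN}-Z)\le a|t|N$ as forms, for small $t$. Then $Z$ is essentially self-adjoint and $\|Z\xi\|\le2a\|N\xi\|$.
\end{lem}

\begin{proof}
The operator $B=N^{-1/2}ZN^{-1/2}$ satisfies $\|B\|\le a$ and $\|[N,B]\|\le a$, so \cite[Theorem X.36]{RS75} applies. The constant comes from $ZN^{-1}=B+[N^{1/2},B]N^{-1/2}$ and
$[N^{1/2},B]=\frac1\pi\int_0^\infty s^{1/2}(N+s)^{-1}[N,B](N+s)^{-1}ds$.
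\end{proof}

Let $\A_\RR$ be the $\U(1)$-current net \cite{BMT88}, which has $c=1$. Its tensor power $\A_\RR^{\otimes r}$ is generated on Fock space by the unitaries $e^{iJ(f)}$, $f\in C^\infty(S^1,\RR^r)$, where $[J(f),J(g)]=\frac{i}{2\pi}\int f\cdot dg$.

\begin{defi}\label{realization}
Let $\A,\B$ be conformal nets. An \textbf{embedding on the line} of $\A$ into $\B$ is a unital *-morphism $\iota$ on $\fA$ which maps $\A(I)$ normally into $\B(I)$ for every bounded $I$, preserves the vacuum states, and intertwines translations and dilations. It is a \textbf{free field realization} with \textbf{background charge} $Q\in\RR^r$ if $\B=\A_\RR^{\otimes r}\otimes\C$ for a conformal net $\C$, and
\begin{equation}\label{improved}
\iota(T_\A(f))=T_\B(f)+J(Qf'),\qquad f\in C_c^\infty(\RR).
\end{equation}
\end{defi}

Here and below, normal morphisms act on affiliated self-adjoint operators by the spectral theorem, and sums of fields are understood as closures. The vectors $T_\B(f)\Omega$ and $J(g)\Omega$ are orthogonal, as they belong to M\"obius representations of different lowest weights. So the vacuum expectation of \eqref{virrel} shows that, for every free field realization,
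\begin{equation}\label{cformula}
c_\A=r+12|Q|^2+c_\C .
\end{equation}

\section{States with bounded energy}\label{sec:energy}

In Sections \ref{sec:energy} to \ref{sec:dual}, $\A$ is a non-trivial conformal net. Here we show that limits of states with bounded local energy are locally normal. Statements of this kind are usually derived from phase space conditions \cite{BP90}. We derive ours from locality, by an analytic continuation familiar from the proofs of Borchers' theorem \cite{AZ05}. Let $\Pi_a$ be the spectral projection of $P$ for $[0,a]$.

\begin{lem}\label{entire}
Let $x=x^*\in\A(0,1)$ and let $\xi\in\Pi_a\Hil$ be a unit vector. Then $F(\lambda)=(\xi,\delta_\lambda(x)\xi)$, $\lambda>0$, extends to an entire function with $|F(\lambda)|\le\|x\|e^{a|\im\lambda|}$. Moreover,
\begin{equation}\label{bernstein}
|(\xi,x\xi)-\omega(x)|\le a\|x\| .
\end{equation}
\end{lem}

\begin{proof}
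Let $S=j\Delta^{1/2}$ be the Tomita operator of $(\A(0,\infty),\Omega)$. Then $\Delta^{-is}=D(e^{2\pi s})$ and $je^{itP}j=e^{-itP}$. Put $B=xe^{iP}$. For $y=y^*\in\A(0,\infty)$ we have $By\Omega=x\tau_1(y)\Omega$, and $x\tau_1(y)\in\A(0,\infty)$ is self-adjoint by locality. Hence $BS\subset SB$, that is, $jBj\,\Delta^{1/2}\subset\Delta^{1/2}B$. By the three lines theorem, $s\mapsto\Delta^{-is}B\Delta^{is}$ extends to a weakly continuous function on the strip $0\le\im s\le1/2$, analytic inside and bounded by $\|x\|$, with value $\Delta^{-is}jBj\Delta^{is}$ at $s+i/2$.

In the variable $\lambda=e^{2\pi s}$ this is a function $B(\lambda)$ on the closed upper half-plane minus $0$, with
\[
B(\lambda)=\delta_\lambda(x)e^{i\lambda P},\qquad B(-\lambda)=\delta_\lambda(jxj)e^{-i\lambda P},\qquad\lambda>0 .
\]
So $(\xi,B(\lambda)e^{-i\lambda P}\xi)$ extends $F$, is bounded by $\|x\|e^{a\im\lambda}$, and is real on $\RR\setminus\{0\}$. Schwarz reflection extends it to $\CC\setminus\{0\}$. The singularity at $0$ is removable, and $F(0)=\omega(x)$ by \eqref{scaling}. Bernstein's inequality gives $|F'|\le a\|x\|$ on $\RR$, whence \eqref{bernstein}.
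\end{proof}

\begin{prop}\label{uniform}
Let $I$ be a bounded interval and let $x_k\in\A(I)$, $0\le x_k\le1$, with $\omega(x_k)\to0$. If $\xi_k$ are unit vectors with $\sup_k(\xi_k,P\xi_k)<\infty$, then $(\xi_k,x_k\xi_k)\to0$.
\end{prop}

\begin{proof}
We may assume that $I=(0,1)$ and $x_k\neq0$. It suffices to show that $\|x_k^{1/2}\Pi_a\|\to0$ for every $a$. Put $\eps_k=\omega(x_k)^{1/2}$ and $y_k=\int_0^1\tau_t(x_k)dt\in\A(0,2)$. Let $q_k$ be the spectral projection of $y_k$ for $(\eps_k,\infty)$, so that $\omega(q_k)\le\eps_k$.

Take any unit vectors $\zeta_k\in(1-q_k)\Hil$. The functions $G_k(z)=x_k^{1/2}e^{-izP}\zeta_k$ are analytic and bounded by $1$ in the lower half-plane, and $\int_0^1\|G_k(t)\|^2dt=(\zeta_k,y_k\zeta_k)\le\eps_k$. As $\log\|G_k\|$ is subharmonic, $G_k(-i\beta)\to0$ for every $\beta>0$. Therefore $\|x_k^{1/2}h(P)(1-q_k)\|\to0$ for $h(p)=e^{-\beta p}$, and then for all $h\in C_0[0,\infty)$ by the Stone--Weierstrass theorem.

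Choose a real $h$ supported in $[0,1/4]$ and equal to $1$ on $[0,1/5]$. By \eqref{bernstein}, rescaled to the interval $(0,2)$, every $\eta\in\Pi_{1/4}\Hil$ satisfies $\|q_k\eta\|^2\le(\eps_k+1/2)\|\eta\|^2$. For large $k$ we get
\[
\|\Pi_{1/5}\,x_k^{1/2}\|\le\|h(P)x_k^{1/2}\|\le2\|(1-q_k)h(P)x_k^{1/2}\|\to0 .
\]

Now let $a$ be arbitrary, and take unit vectors $\eta_k\in\Pi_a\Hil$. By Lemma \ref{entire}, the entire functions $F_k(\lambda)=(\eta_k,\delta_\lambda(x_k)\eta_k)$ are locally uniformly bounded. For $0<\lambda\le1/(5a)$ we have $D(\lambda)^*\eta_k\in\Pi_{1/5}\Hil$, so $F_k(\lambda)\to0$. By Vitali's theorem $F_k(1)\to0$.
\end{proof}

Diffeomorphism covariance allows us to replace the total energy by the local energy.

\begin{cor}\label{normallimit}
Let $I$ be a bounded interval and let $g\in C_c^\infty(\RR)$, $0\le g\le1$, be equal to $1$ near $\bar I$. If a state $\varphi$ on $\fA$ is a weak* limit of locally normal states $\varphi_i$ with $\sup_i\varphi_i(T(g)^2)<\infty$, then $\varphi$ is normal on $\A(I)$.
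\end{cor}

\begin{proof}
Otherwise there are projections $x_k\downarrow0$ in $\A(I)$ with $\inf_k\varphi(x_k)>0$. Every normal state on a local algebra is a vector state, and $\D$ is a core for $T(g)$. So there are unit vectors $\xi_k\in\D$ with $\inf_k(\xi_k,x_k\xi_k)>0$ and $\sup_k(\xi_k,T(g)\xi_k)<\infty$.

We may assume $0\in I$. The period of $v_\eps=g\partial_u+\eps(1-g)\partial_\theta$ has the form $\pi/a$, where $a\to0$ as $\eps\to0$. Let $\gamma_\eps$ be the diffeomorphism that fixes $0$ and carries $v_\eps$ to $(1+a^2u^2)\partial_u$. By \eqref{Hcov},
\[
U(\gamma_\eps)H(v_\eps)U(\gamma_\eps)^*=P+a^2T(u^2\partial_u)-ca/12\geq P-ca/12 .
\]
Near $\bar I$ we have $\gamma_\eps(u)=\tan(au)/a$, which converges smoothly to $u$. The action of $\Ad U(\gamma_\eps)$ on $\A(I)$ depends only on the restriction of $\gamma_\eps$ to $I$, so $\Ad U(\gamma_\eps)(x_k)\to x_k$ strongly as $\eps\to0$. Choose $\eps_k$ small enough. Then the projections $\Ad U(\gamma_{\eps_k})(x_k)$ lie in a fixed local algebra and their vacuum expectations tend to $0$. By \eqref{QEI}, the expectations of $P$ in the vectors $U(\gamma_{\eps_k})\xi_k$ are bounded. This contradicts Proposition \ref{uniform}.
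\end{proof}

\section{Regular ground states}\label{sec:ground}

\begin{defi}
A \textbf{ground state} is a locally normal, translation invariant state $\varphi$ on $\fA$ such that the generator $P_\varphi$ of translations in the GNS representation $(\pi_\varphi,\Omega_\varphi)$ is positive. We call it \textbf{regular} with constant $C$ if, for every $g$ supported in an interval of length $1$, the domain of $\pi_\varphi(T(g))$ contains $D(P_\varphi)$ and
\[
\|\pi_\varphi(T(g))\xi\|\le C\|g\|_{C^3}\|(P_\varphi+1)\xi\|,\qquad\xi\in D(P_\varphi).
\]
We denote the set of these states by $\G_C$.
\end{defi}

Let $\fA_1$ be the set of $x\in\fA$ for which $\dot x=\frac{d}{dt}\tau_t(x)|_{t=0}$ exists in norm. Smearing over translations approximates any element of $\fA$ strongly by elements of $\fA_1$, within a fixed local algebra. Also, $\pi_\varphi(\fA_1)\Omega_\varphi$ is a core for $P_\varphi$. Hence a locally normal state $\varphi$ belongs to $\G_C$ if and only if
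\begin{equation}\label{GC}
\varphi(\dot x)=0,\qquad-i\varphi(x^*\dot x)\geq0,\qquad
\varphi\big(x^*\min(T(g)^2,n)\,x\big)\le C^2\|g\|_{C^3}^2\,\varphi\big(|x-i\dot x|^2\big)
\end{equation}
for all $x\in\fA_1$, all $n\geq1$ and all $g$ as above.

\begin{lem}\label{pure}
The vacuum is a pure regular ground state. Each $\G_C$ is convex and weak* compact, and its extreme points are pure states.
\end{lem}

\begin{proof}
The vacuum is pure because $\A(0,\infty)$ is a factor with commutant $\A(-\infty,0)$. Apply \eqref{QEI} to $(1\pm g)\partial_u$, with $\|g\|_{C^2}\le1$ and $\supp g\subset[0,2]$, and use translation covariance. This gives $\pm T(g)\le C\|g\|_{C^2}(P+1)$ on $\D$ for all $g$ supported in an interval of length $2$. By Lemma \ref{commthm}, $\omega$ is regular.

The conditions \eqref{GC} are closed and convex, and limits of states in $\G_C$ are locally normal by Corollary \ref{normallimit}. So $\G_C$ is convex and compact. Let $\varphi\in\G_C$ and let $z\in\pi_\varphi(\fA)'$ be a projection. The function
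\[
t\mapsto(z\Omega_\varphi,\pi_\varphi(\tau_t(x))\Omega_\varphi)=(\Omega_\varphi,\pi_\varphi(\tau_t(x))z\Omega_\varphi)
\]
has bounded analytic extensions to both half-planes, so it is constant. Thus $z\Omega_\varphi$ is invariant and $z$ commutes with $P_\varphi$. The states defined by $z\Omega_\varphi$ and $(1-z)\Omega_\varphi$ then lie in $\G_C$. If $\varphi$ is extreme, $z$ must be a scalar.
\end{proof}

To produce other ground states, we study how the energy of an impurity depends on the size of the circle. In the angle variable, let
\[
G_1=(-\tfrac\pi4,\tfrac\pi4),\qquad G_2=G_1+\pi,\qquad E=(\tfrac\pi4,\tfrac{3\pi}4)\cup(\tfrac{5\pi}4,\tfrac{7\pi}4),
\]
so that $E'=G_1\cup G_2$. Put $\N=\A(E)$ and $\M=\A(E')'$.

\begin{defi}\label{steps}
Given $a,b>0$, choose a strictly positive vector field $v$, equal to $\partial_\theta$ near $\bar E$, whose flow crosses $G_1$ in time $a$ and $G_2$ in time $b$. For $m=m^*\in\M$, put
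\[
e_m(a,b):=\inf\spec\,(H(v)-m).
\]
A \textbf{step} of a function $e=e_m(\,\cdot\,,b)$ is a triple $(a,a^*,\ell)$ of positive numbers with
\[
|a^*-a|\le\ell,\qquad e(a^*)-e(a)\geq1/\ell .
\]
We say that $\A$ has \textbf{sharp steps} if, as $m$ and $b$ vary, there are steps with arbitrarily small ratio $\ell/a$.
\end{defi}

Two choices of $v$ are conjugate by a diffeomorphism $\gamma$ supported in $E'$, and $U(\gamma)$ commutes with $m$. So $e_m$ is well defined by \eqref{Hcov}. It is a bounded function, because it differs by at most $\|m\|$ from $\inf\spec H(v)=-\pi c/(12(\pi+a+b))$.

\begin{prop}\label{nosteps}
If $\A$ is strongly additive and does not have sharp steps, then $\A$ is completely rational.
\end{prop}

\begin{proof}
By assumption there is $\eps>0$ such that $e_m(a^*,b)-e_m(a,b)<1/(\eps a)$ whenever $a^*\le a\le(1+\eps)a^*$, for all $m$ and $b$. The rotation by $\pi$ gives the same estimate in the second variable. Summing along geometric progressions, we find a constant $C_1$, \emph{independent of $m$}, with
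\[
e_m(a,b)\geq e_m(\tfrac\pi2,\tfrac\pi2)-C_1=\inf\spec(L_0-m)-\tfrac c{24}-C_1,\qquad a,b\geq\tfrac\pi2 .
\]
Let $F_n=(\frac1n,\pi-\frac1n)\cup(\pi+\frac1n,2\pi-\frac1n)$, $n\geq2$. Fix a function $0\le g\le1$ supported in $F_2$ and equal to $1$ near $\bar E$. Apply the last inequality to $v=(g+t(1-g))\partial_\theta$, and let $t\to0$ using \eqref{QEI}. We obtain
\begin{equation}\label{impurity}
T(g\partial_\theta)-m\geq\inf\spec(L_0-m)-C_2,\qquad m=m^*\in\M .
\end{equation}

Next we construct a conditional expectation $\M\to\N$, using the double cover of the circle as in \cite{LX04}. The map $\theta\mapsto2\theta$ sends both components of $F_n$ onto $I_n=(\frac2n,2\pi-\frac2n)$. By diffeomorphism covariance and the split property, it induces mutually compatible isomorphisms $\Phi_n:\A(F_n)\to\A(I_n)\otimes\A(I_n)$. These algebras are type III factors, so $\Phi_n=\Ad W_n^*$ for unitaries $W_n:\Hil\otimes\Hil\to\Hil$. Let $\Psi$ be a pointwise ultraweak cluster point of the maps $\Ad W_n^*$ on $\M$.

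Since $\M$ commutes with $\A(F_n\cap E')$, the range of $\Psi$ commutes with the algebras of the arcs $(0,\frac\pi2)$ and $(\frac{3\pi}2,2\pi)$ in both tensor factors. By strong additivity and Haag duality, it is contained in $\A(I)\otimes\A(I)=\Phi_2(\N)$, where $I=(\frac\pi2,\frac{3\pi}2)$. Hence $\mathcal E=\Phi_2^{-1}\circ\Psi$ is a conditional expectation of $\M$ onto $\N$.

To see that $\mathcal E$ is normal, it is enough to show that $\psi=(\omega\otimes\omega)\circ\Psi$ is normal, because $\omega\otimes\omega$ is faithful on $\Phi_2(\N)$. The state $\psi$ is a cluster point of the vector states of $\xi_n=W_n(\Omega\otimes\Omega)$. Up to a constant, $W_n^*T(g\partial_\theta)W_n$ is a sum of smeared stress-energy tensors of the two factors, and it does not depend on $n$. So $(\xi_n,T(g\partial_\theta)\xi_n)$ is finite and independent of $n$, and \eqref{impurity} yields
\[
\psi(m)\le C_3-\inf\spec(L_0-m),\qquad m=m^*\in\M .
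\]
Let $p_k\downarrow0$ be projections in $\M$ and let $t>0$. A unit vector with $(\xi,(L_0-tp_k)\xi)\le0$ has $(\xi,P\xi)\le2t$. Moreover $\M\subset\A(G_2')$, and $G_2'$ is a bounded interval. By Proposition \ref{uniform}, $\inf\spec(L_0-tp_k)\to0$. Thus $\lim_k\psi(p_k)\le C_3/t$ for every $t$, and $\psi$ is normal.

By strong additivity $\N'\cap\M=\CC1$, so $\mathcal E$ is also faithful. The rotation by $\pi/2$ carries $\N\subset\M$ to $\M'\subset\N'$. Hence there is a normal faithful conditional expectation $\N'\to\M'$ as well. For an irreducible subfactor, normal faithful semifinite operator valued weights are unique up to a scalar \cite{Haa79}. So the dual weight $\mathcal E^{-1}:\N'\to\M'$ is bounded, which means that the index is finite \cite{Kos86}.
\end{proof}

\begin{prop}\label{yessteps}
If $\A$ has sharp steps, then it has a pure regular ground state different from $\omega$.
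\end{prop}

\begin{proof}
We begin with a point selection argument, of the kind used in the blow-up lemmas of Brody and Hofer. For $k\geq4$, take a step $(a,a^*,\ell)$ of some $e=e_m(\,\cdot\,,b)$ with $\ell/a\le1/k$. Suppose that $e(a)-e(a_1)>4/\ell$ for some $a_1$ with $|a_1-a|\le\ell$, and let $a_2=(a+a_1)/2$. Then $(a_2,a,\ell/2)$ or $(a_1,a_2,\ell/2)$ is again a step. As $e$ is bounded, this replacement can be repeated only finitely many times, and $a$ moves in total by less than twice the initial $\ell$. We end with a step such that $\ell/a\le2/k$ and
\begin{equation}\label{picked}
\ell\,(e(a+s\ell)-e(a))\geq-4\ \text{ for all }|s|\le1,\qquad\ell\,(e(a+s_k\ell)-e(a))\geq1\ \text{ for some }|s_k|\le1 .
\end{equation}

Let $v$ be as in Definition \ref{steps} and put $R_k=a/(2\ell)\geq k/4$. Choose a diffeomorphism $\gamma$ which maps $G_1$ onto the interval $|u|<R_k$ and carries $\ell v$ to $\partial_u$ there. Define
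\[
P_k:=\ell\,U(\gamma)\big(H(v)-m-e(a)\big)U(\gamma)^*=H(\gamma_*(\ell v))-\ell\,U(\gamma)mU(\gamma)^*-\ell e(a).
\]
This operator is self-adjoint on $D(L_0)$, and $\inf\spec P_k=0$. Since $U(\gamma)mU(\gamma)^*$ commutes with $\A(-R_k,R_k)$, the Trotter formula shows that $\Ad e^{itP_k}=\tau_t$ on $\A(I)$ whenever $\bar I$ and $\bar I+t$ lie in $(-R_k,R_k)$.

Let $g\in C_c^\infty(-R_k,R_k)$, $g>-1$. Adding $g\partial_u$ to $\gamma_*(\ell v)$ amounts to changing $a$ into $a+s(g)\ell$, where $s(g)=-\int\frac{g}{1+g}du$. By \eqref{Hcov} and \eqref{Hpert},
\begin{equation}\label{key}
P_k+T(g)+\frac c{48\pi}\int\frac{g'^2}{1+g}\,du\ \geq\ \ell\,\big(e(a+s(g)\ell)-e(a)\big).
\end{equation}
If $g$ is supported in an interval of length $2$ and $\|g\|_{C^1}\le1/3$, then $|s(\pm g)|\le1$, so \eqref{picked} and \eqref{key} give $\pm T(g)\le P_k+4+c$. By Lemma \ref{commthm} there is a constant $C$, independent of $k$, such that
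\begin{equation}\label{opbound}
\|T(g)\xi\|\le C\|g\|_{C^3}\|(P_k+1)\xi\|
\end{equation}
for all $g\in C_c^\infty(-R_k,R_k)$ supported in an interval of length $1$.

Choose unit vectors $\xi_k$ with $\|P_k\xi_k\|\le1/k$, and let $\varphi$ be the limit of their vector states on $\fA$ along a free ultrafilter. By \eqref{opbound}, $\|T(g)\xi_k\|$ is bounded in $k$ for every $g\in C_c^\infty(\RR)$. So $\varphi$ is locally normal by Corollary \ref{normallimit}. For $x\in\fA_1$ and large $k$ we have $P_kx\xi_k=xP_k\xi_k-i\dot x\xi_k$. Together with $P_k\geq0$ and \eqref{opbound}, this gives \eqref{GC} in the limit. Thus $\varphi\in\G_C$.

Finally, choose $h\in C_c^\infty(\RR)$ with $0\le h\le1$, $\int h\geq3$ and $\frac c{48\pi}\int h'^2\le1$. Then $s(h/2)\le-1$ and $s(-h/2)\geq1$, so $s(t_kh)=s_k$ for some $|t_k|\le1/2$. Evaluating \eqref{key} with $g=t_kh$ in the vector $\xi_k$, we get
\[
\tfrac1k+t_k(\xi_k,T(h)\xi_k)+\tfrac12\geq1
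\]
for large $k$. The second moments of $T(h)$ are bounded, so the first moments pass to the limit, and $|\varphi(T(h))|\geq1$. Hence $\varphi\neq\omega$. By Lemma \ref{pure} and the Krein--Milman theorem, $\G_C$ contains a pure state different from $\omega$.
\end{proof}

\section{The dual net of a ground state}\label{sec:dual}

In this section $\varphi$ is a pure regular ground state, with GNS triple $(\pi,\K,\hat\Omega)$ and translation generator $\hat P$. By locality and purity, $\pi(\tau_t(x))\to\varphi(x)1$ weakly as $t\to\infty$. So the translation invariant vectors are the multiples of $\hat\Omega$. By the Reeh--Schlieder argument, $\hat\Omega$ is cyclic for $\pi(\A(I))$ for every bounded $I$. Following \cite{Tan18}, put
\[
\B(a,\infty):=\bigvee_{b>a}\pi(\A(a,b)),\qquad\B(a,b):=\B(a,\infty)\cap\B(b,\infty)'\supset\pi(\A(a,b)).
\]
The vector $\hat\Omega$ is cyclic and separating for all these algebras, and $e^{it\hat P}$, $t\geq0$, compresses $\B(0,\infty)$. In this situation, \cite[Corollary 1.9]{GLW98} states that $\B$ extends to a strongly additive M\"obius covariant net $(\B,\hat U,\hat\Omega)$ on $S^1$, whose translations are generated by $\hat P$. We call it the \textbf{dual net} of $\varphi$. For $\varphi=\omega$ it is the usual dual net $\A^d$.

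Let $\hat L_0$ be the conformal Hamiltonian of $\B$, and $\hat\D=C^\infty(\hat L_0)$. By regularity and translation invariance, $\varphi(T(f))=\kappa\int f\,du$ for a constant $\kappa$. Put
\[
\Theta(f):=\pi(T(f))-\varphi(T(f)),\qquad f\in C_c^\infty(\RR).
\]
This field is affiliated with $\B$ and translation covariant. In general it is not M\"obius covariant under $\hat U$, and our first task is to decompose it into covariant fields.

\begin{lem}\label{vectors}
There are continuous, real linear, M\"obius equivariant maps $\mathsf x,\mathsf y$ from functions on $S^1$ to $\K$, and $\mathsf t$ from vector fields on $S^1$ to $\K$, such that
\[
\Theta(f)\hat\Omega=\mathsf x(f)+\mathsf y(f')+\mathsf t(f\partial_u),\qquad f\in C_c^\infty(\RR).
\]
They take values in the isotypic components of $\hat U$ with lowest weights $1$, $1$ and $2$, respectively.
\end{lem}

\begin{proof}
By the Bisognano--Wichmann theorem, the real subspaces $\overline{\B(I)_{sa}\hat\Omega}$ are determined by $\hat U$ and the PCT operator. We decompose this representation into irreducibles, which are described in \cite[Section 2]{GLW98} and \cite{Lon08}. This gives
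\[
\K\ominus\CC\hat\Omega=\bigoplus_\alpha L^2(\RR_+,p^{2d_\alpha-1}dp),
\]
where $d_\alpha\geq1$ is the lowest weight of the summand and $\hat P$ is multiplication by $p$. For bounded $I$, the real subspace of $I$ decomposes accordingly. Its $\alpha$-th component is the closure of the set of Fourier transforms $\hat g(p)=\int g(u)e^{ipu}du$ with $g\in C_c^\infty(I)$. The map $g\mapsto\hat g$ extends continuously and equivariantly to functions on $S^1$ if $d_\alpha=1$, and to vector fields if $d_\alpha=2$. The estimate $|\hat g(p)|^2\le|I|\,\|g\|_{2}^2$ controls small $p$, so the norm of the summand dominates a multiple of $\|g\|_2$ on $C_c^\infty(I)$. Thus every vector in the closure is the Fourier transform of a real $L^2$ function supported in $\bar I$.

Translation covariance gives $\hat g(\hat P)\Theta(f)\hat\Omega=\Theta(f*g)\hat\Omega=\hat f(\hat P)\Theta(g)\hat\Omega$. So the components of $\Theta(f)\hat\Omega$ are $\hat f\phi_\alpha$, for measurable functions $\phi_\alpha$ independent of $f$. Let $W_s=e^{is\pi(T(f))}$. By the transformation law, $W_s\pi(T(g))W_s^*=\pi(T(g_s))+b_s$, with $g_s$ and $b_s$ smooth in $s$. Hence
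\[
(W_s^*\hat\Omega,\pi(T(g))\hat\Omega)=\big((\pi(T(g_s))+b_s)\hat\Omega,W_s\hat\Omega\big).
\]
By regularity we may differentiate at $s=0$, and we obtain the expectation of \eqref{virrel}:
\[
2\im(\Theta(f)\hat\Omega,\Theta(g)\hat\Omega)=\kappa\int(fg'-f'g)\,du-\frac c{24\pi}\int fg'''\,du .
\]
In terms of Fourier transforms, this says that for some constants $k_1,k_3$,
\begin{equation}\label{spectral}
\sum_\alpha|\phi_\alpha(p)|^2p^{2d_\alpha-1}=k_1p+k_3p^3\qquad\text{for almost all }p>0 .
\end{equation}

Put $\phi_\alpha(-p)=\overline{\phi_\alpha(p)}$. If $\supp f\subset I$, then $\Theta(f)\hat\Omega\in\overline{\B(I)_{sa}\hat\Omega}$, so $\hat f\phi_\alpha$ is the Fourier transform of a real $L^2$ function supported in $\bar I$. In particular $\phi_\alpha$ is bounded near $0$, and by \eqref{spectral} it is polynomially bounded. Letting $I$ shrink to $0$, we see that $\phi_\alpha$ is the Fourier transform of a real distribution supported at $0$. So it is a real polynomial in $ip$. By \eqref{spectral}, its degree is at most $1$ if $d_\alpha=1$, it is constant if $d_\alpha=2$, and it vanishes if $d_\alpha\geq3$. Again by \eqref{spectral}, the coefficients are square summable in $\alpha$. The three kinds of coefficients define $\mathsf x$, $\mathsf y$ and $\mathsf t$.
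\end{proof}

We say that a symmetric operator $Z$ on $\hat\D$ is \textbf{localized} in an interval $I\subset S^1$ if
\[
(Z\xi,y\eta)=(\xi,yZ\eta),\qquad y\in\B(I'),\quad\xi,\eta\in\hat\D .
\]
Such an operator is determined by $Z\hat\Omega$, since $\B(I')\hat\Omega$ is dense. If it is essentially self-adjoint, its closure is affiliated with $\B(I)$.

\begin{lem}\label{fields}
There are M\"obius covariant operator valued distributions $X,Y,\hat T$ on $S^1$, with invariant domain $\hat\D$, which give $\mathsf x,\mathsf y,\mathsf t$ when applied to $\hat\Omega$. They are localized in every interval containing the support of the test function, and they satisfy linear energy bounds with respect to $\hat L_0$. All sums $X(f)+Y(g)+\hat T(v)$ are essentially self-adjoint on $\hat\D$, and
\begin{equation}\label{decomp}
\Theta(f)=\hat T(f)+X(f)+Y(f'),\qquad f\in C_c^\infty(\RR).
\end{equation}
\end{lem}

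\begin{proof}
Let $f\in C_c^\infty(1,2)$, viewed as a vector field. Consider the M\"obius maps $\gamma_1(u)=u$, $\gamma_2(u)=2u$, $\gamma_3(u)=-1/u$, and the operators $\Theta_i(f)=\hat U(\gamma_i)^*\Theta(\gamma_{i*}f)\hat U(\gamma_i)$ on $\hat\D$. They are localized in $(1,2)$. By regularity, and since $\hat P$ is bounded relative to $\hat L_0$, we have $\|\Theta_i(f)\xi\|\le C\|f\|_{C^3}\|(\hat L_0+1)\xi\|$. By Lemma \ref{vectors},
\[
\Theta_i(f)\hat\Omega=\mathsf x(\gamma_i'f)+\mathsf y(f'+f\gamma_i''/\gamma_i')+\mathsf t(f\partial_u).
\]
Therefore the formulas
\begin{align*}
X(f)&:=\Theta_2(f)-\Theta_1(f),\\
Y(-2f/u)&:=\Theta_3(f)-\Theta_1(f)-X((u^{-2}-1)f),\\
\hat T(f)&:=\Theta_1(f)-X(f)-Y(f')
\end{align*}
define operators localized in $(1,2)$ with the required action on $\hat\Omega$. Conjugating with $\hat U$, we obtain such operators for every interval. As localized operators are determined by their value on $\hat\Omega$, these definitions are covariant and compatible with inclusions of intervals. A partition of unity extends them to all test functions on $S^1$, and each of the three fields satisfies $\|Z(f)\xi\|\le C\|f\|_{C^4}\|(\hat L_0+1)\xi\|$.

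Rotation covariance gives $[\hat L_0,Z(f)]=iZ(\partial_\theta f)$. So $\hat\D$ is invariant, and essential self-adjointness follows from Lemma \ref{commthm}. The two sides of \eqref{decomp} are localized and agree on $\hat\Omega$. Hence they agree on $\hat\D$, and then as self-adjoint operators.
\end{proof}

Let $\mathfrak h$ be the real span of the fields $X$ and $Y$. The next argument is a variant of the L\"uscher--Mack theorem.

\begin{lem}\label{relations}
We have $X(1)=0$, and on M\"obius vector fields $\hat T$ gives the generators of $\hat U$. The field $\hat T$ satisfies the Virasoro relations. There is a Euclidean scalar product on $\mathfrak h$ such that
\[
[Z(f),\tilde Z(g)]=\frac i{2\pi}\langle Z,\tilde Z\rangle\int f\,dg,\qquad[\hat T(v),Z(g)]=iZ(v(g)),\qquad Z,\tilde Z\in\mathfrak h .
\]
\end{lem}

\begin{proof}
Put $A=X(1)+\hat T(\partial_u)$. The vector $A\hat\Omega$ is translation invariant and orthogonal to $\hat\Omega$, so it is zero. Let $y\in\pi(\A(I))$ and let $f\in C_c^\infty(\RR)$ be equal to $1$ near $\bar I$. By \eqref{decomp}, $A-\Theta(f)$ is localized in $I'$. Also $\Ad e^{it\Theta(f)}(y)=\Ad e^{it\hat P}(y)$ for small $t$. Hence, for $\xi\in\hat\D$,
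\[
(A\xi,y\hat\Omega)=(\Theta(f)\xi,y\hat\Omega)-(\xi,y\,\Theta(f)\hat\Omega)=(\hat P\xi,y\hat\Omega).
\]
So $A=\hat P$. Conjugating with dilations, we get $X(1)+\lambda\hat T(\partial_u)=\lambda\hat P$ for all $\lambda>0$. Thus $X(1)=0$ and $\hat T(\partial_u)=\hat P$. The M\"obius conjugates of $\partial_u$ span all M\"obius vector fields, which proves the first statement.

Let $W$ be the space generated from $\hat\Omega$ by the Fourier modes $X_n,Y_n,\hat T_n$. The three fields satisfy energy bounds and commute when smeared with disjointly supported functions. So they are mutually local in the sense of vertex algebras \cite[Appendix A]{CKLW18}. By the existence theorem \cite[Theorem 4.5]{Kac98}, $W$ is a vertex algebra. It is graded by $\hat L_0$, with $W_0=\CC\hat\Omega$ and no negative weights.

The commutator formula expresses all brackets through the non-negative products of the quasi-primary vectors $X_{-1}\hat\Omega$, $Y_{-1}\hat\Omega$ and $\nu=\hat T_{-2}\hat\Omega$. These products are known. Indeed, $\hat T_{-1},\hat T_0,\hat T_1$ are the M\"obius generators, $X_0=0$, and $Y_0Y_{-1}\hat\Omega=0$ by skew-symmetry, while $\hat T_2\nu$ and $Z_1\tilde Z_{-1}\hat\Omega$ are multiples of $\hat\Omega$. This gives the stated relations on $W$, with $\langle Z,\tilde Z\rangle=(Z_{-1}\hat\Omega,\tilde Z_{-1}\hat\Omega)$.

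In particular the smeared relations hold on $\hat\Omega$. If the two test functions are supported in a common interval, then $i$ times the difference of the two sides is localized there and annihilates $\hat\Omega$. So it vanishes on $\hat\D$. A partition of unity gives the general case.
\end{proof}

\begin{prop}\label{Bconformal}
The net $\B$ is conformal, with stress-energy tensor $\hat T$.
\end{prop}

\begin{proof}
The $\hat T_n$ form a unitary positive energy representation of the Virasoro algebra with $e^{2\pi i\hat L_0}=1$. By \cite{GW85}, \cite{TL99}, it integrates to a projective representation of $\Diff_+(S^1)$, which extends $\hat U$ by Lemma \ref{relations}. The group of diffeomorphisms with compact support in $I$ is simple, hence generated by flows. So it is represented in $\B(I)$. By outer regularity, the same holds for all diffeomorphisms that fix $I'$ pointwise.

It remains to check covariance. By M\"obius covariance, we only need to consider $\gamma$ with $\gamma I=I$. Given $\tilde I\supset\bar I$, write $\gamma=\gamma_1\gamma_2$ with $\gamma_1$ supported in $\tilde I$ and $\gamma_2$ supported in $I'$. Then $\Ad\hat U(\gamma)$ maps $\B(I)$ into $\B(\tilde I)$, hence into $\B(I)$ by outer regularity. The same applies to $\gamma^{-1}$.
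\end{proof}

We now remove the term $X(f)$ from \eqref{decomp} by shifting the current by a constant.

\begin{prop}\label{shift}
There is an embedding on the line $\iota$ of $\A$ into $\B$ with $\iota(T(f))=\hat T(f)+Y(f')$, and $\iota=\pi$ if $X=0$. Moreover, $Y(1)=0$. If $\A$ is strongly additive, then $Y=0$.
\end{prop}

For the proof we need a general fact.

\begin{lem}\label{modular}
Let $(\B,\hat U,\hat\Omega)$ be any M\"obius covariant net. Let $\iota$ be a vacuum preserving *-morphism on $\fA$ with $\iota(\A(I))\subset\B(I)$ for bounded $I$. Then the isometry $V:x\Omega\mapsto\iota(x)\hat\Omega$ intertwines the dilations. If $\A$ is strongly additive, it intertwines all M\"obius transformations.
\end{lem}

\begin{proof}
Let $I=(0,\infty)$, or let $I$ be any bounded interval if $\A$ is strongly additive. In both cases, the algebras of the bounded intervals contained in $I$ generate $\A(I)$, and those of the bounded intervals contained in $I'$ generate $\A(I')$. By Kaplansky's theorem, the *-algebras they generate give cores for the Tomita operators $S_I$ and $S_{I'}$. So $VS_I\subset\hat S_IV$ and $VS_{I'}\subset\hat S_{I'}V$. By Haag duality, $S_{I'}=S_I^*$ in both nets. Hence $V\Delta_I\subset\hat\Delta_IV$, and $V$ intertwines the modular groups. The claim follows from the Bisognano--Wichmann theorem, since the dilation groups of the bounded intervals generate $\PSL(2,\RR)$.
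\end{proof}

\begin{proof}[Proof of Proposition \ref{shift}]
By the linear energy bounds, the exponentials of our fields preserve $\hat\D$ and the commutation relations can be integrated \cite[Section 2]{TL99}. In particular, the currents in $\mathfrak h$ satisfy the Weyl relations. So for $Z\in\mathfrak h$, the action of $\Ad e^{iZ(h)}$ on $\B(I)$ depends only on the restriction of $h$ to a neighbourhood of $\bar I$. By outer regularity it is an automorphism of $\B(I)$.

For bounded $I$, let $\beta=\Ad e^{iX(h)}$ on $\B(I)$, where $h(u)=-u$ near $\bar I$. Let $\alpha_s=\Ad e^{isY(1)}$. The automorphisms $\alpha_s$ commute with $\beta$ and with the M\"obius action, and $Y(1)\hat\Omega=0$. Put $\iota=\beta\circ\pi$. By Lemma \ref{relations}, $\beta(\hat T(f))=\hat T(f)-X(f)$ up to a constant, and $\beta$ changes the currents by constants. So \eqref{decomp} gives
\begin{equation}\label{shifted}
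\iota(T(f))=\hat T(f)+Y(f')+\text{const}.
\end{equation}

Let $\gamma_t$ be the flow of $(a+bu)\partial_u$, let $x\in\A(I)$, and fix $t$. Take $f(u)=a+bu$ on a sufficiently large interval. Then $\Ad U(\gamma_t)(x)=\Ad e^{itT(f)}(x)$. On the algebras of the intervals swept out by $I$, the unitaries $e^{is\hat T(f)}$ implement $\gamma_s$ and the unitaries $e^{isY(f')}$ implement $\alpha_{bs}$. By \eqref{shifted} and the Trotter formula,
\begin{equation}\label{twisted}
\iota\circ\Ad U(\gamma_t)=\Ad\hat U(\gamma_t)\circ\alpha_{bt}\circ\iota .
\end{equation}
Hence the locally normal state $(\hat\Omega,\iota(\,\cdot\,)\hat\Omega)$ is dilation invariant, and by \eqref{scaling} it equals $\omega$. In particular, the constant in \eqref{shifted} is zero.

Let $V$ be as in Lemma \ref{modular}. By \eqref{twisted}, $VD(e^t)=\hat D(e^t)e^{itY(1)}V$, while the lemma gives $VD(e^t)=\hat D(e^t)V$. So $e^{itY(1)}V=V$. Since $\hat\Omega$ is separating for local algebras, $\alpha_t\circ\iota=\iota$, and therefore $\alpha_t\circ\pi=\pi$. As $\hat\Omega$ is cyclic for $\pi$, we conclude that $Y(1)=0$. Now \eqref{twisted} shows that $\iota$ is an embedding on the line.

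If $\A$ is strongly additive, then $V$ intertwines the M\"obius actions. So $VT(f)\Omega=\mathsf t(f\partial_u)+\mathsf y(f')$ lies in the isotypic component of lowest weight $2$. Thus $\mathsf y(f')=0$ for all $f\in C_c^\infty(\RR)$, which gives $\mathsf y=0$ and $Y=0$.
\end{proof}

The following theorem collects the results of this section. It can be seen as a Goldstone theorem for the dilation symmetry.

\begin{thm}\label{goldstone}
Let $\varphi$ be a pure regular ground state on a conformal net $\A$. Then its dual net $\B$ is conformal, and $\B\cong\A_\RR^{\otimes r}\otimes\C$ for some $r\le2$ and some strongly additive conformal net $\C$. There is a free field realization $\iota$ of $\A$ in $\B$, with background charge $Q$, such that:
\begin{enumerate}
\item[$(1)$] If $\varphi\neq\omega$, then $r\geq1$.
\item[$(2)$] If $\A$ is strongly additive, then $Q=0$.
\item[$(3)$] If $\varphi=\omega$ and $\A$ is not strongly additive, then $r=1$, $Q\neq0$, and $\iota$ is the inclusion of $\A$ in $\A^d$.
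\end{enumerate}
\end{thm}

\begin{proof}
Let $r=\dim\mathfrak h$. By Lemma \ref{relations} and Proposition \ref{shift}, an orthonormal basis of $\mathfrak h$ gives a unitary positive energy representation of the rank $r$ Heisenberg algebra in which the zero modes vanish. Such a representation is a multiple of the vacuum representation on the Fock space $\mathcal F$. So $\K=\mathcal F\otimes\K_0$, and the currents generate $\A_\RR^{\otimes r}\otimes1$. By locality and Haag duality,
\[
\A_\RR^{\otimes r}(I)\otimes1\subset\B(I)\subset\A_\RR^{\otimes r}(I)\otimes B(\K_0).
\]
Since $\A_\RR^{\otimes r}(I)$ is a factor, the splitting theorem of Ge and Kadison \cite{GK96} gives $\B(I)=\A_\RR^{\otimes r}(I)\otimes\C(I)$ for a von Neumann algebra $\C(I)$ on $\K_0$.

The currents are M\"obius covariant and act irreducibly on $\mathcal F$. So the M\"obius representation and the vacuum vector factorize, and $\C$ is a M\"obius covariant net. It is strongly additive because $\B$ is. It is conformal because it is a subnet of $\B$, which is conformal by Proposition \ref{Bconformal}. By the uniqueness of the diffeomorphism symmetry, $\hat T$ is the stress-energy tensor of the tensor product. Writing $Y(g)=J(Qg)$, we see that the embedding of Proposition \ref{shift} is a free field realization, and that (2) holds. If $r=0$, then $X=0$, so $\pi=\iota$ and $\varphi=\omega$. This proves (1).

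Let $\varphi=\omega$. Then $\B(0,\infty)=\A(0,\infty)$, so the two nets have the same dilations. Hence $\Theta_2=\Theta_1$ in the proof of Lemma \ref{fields}, that is, $X=0$ and $\iota=\pi$. Suppose that also $Y=0$. Then $\hat T(f)=T(f)$ for all $f\in C_c^\infty(\RR)$. Given a M\"obius vector field $v$ and a bounded interval $I$, take $f\partial_u=v$ near $\bar I$. For small $t$, both $U(\exp tv)$ and $\hat U(\exp tv)$ act on $\A(I)$ as $\Ad e^{itT(f)}$, and both fix $\Omega$. So the two M\"obius representations coincide. Then $\A=\B$, which is strongly additive. This proves (3).
\end{proof}

\section{Free field realization and quantum operations}

We can now prove the structure theorem announced in the introduction.

\begin{thm}\label{main}
Let $\A$ be a conformal net. Then there are an integer $r\geq0$, a completely rational conformal net $\C$, and a free field realization of $\A$ in $\A_\RR^{\otimes r}\otimes\C$ whose background charge $Q$ vanishes if and only if $\A$ is strongly additive. The central charges satisfy $c_\A=r+12|Q|^2+c_\C$.
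\end{thm}

\begin{proof}
We use induction on the integer part of $c_\A$. If $\A$ is completely rational, take $r=0$ and $\C=\A$. Otherwise we choose a pure regular ground state $\varphi$ as follows. If $\A$ is not strongly additive, let $\varphi=\omega$, which is allowed by Lemma \ref{pure}. If $\A$ is strongly additive, it has sharp steps by Proposition \ref{nosteps}, and Proposition \ref{yessteps} provides $\varphi\neq\omega$.

In both cases, Theorem \ref{goldstone} gives a free field realization $\iota_1$ of $\A$ in $\A_\RR^{\otimes r_1}\otimes\C_1$, with $r_1\geq1$ and $\C_1$ strongly additive. Its background charge $Q_1$ vanishes if and only if $\A$ is strongly additive. By \eqref{cformula}, $c_{\C_1}\le c_\A-1$. So this case does not occur for $c_\A<1$, and otherwise the induction hypothesis applies to $\C_1$. It gives a realization $\iota_2$ of $\C_1$ in $\A_\RR^{\otimes r_2}\otimes\C$, with $\C$ completely rational and zero background charge. Then $(\id\otimes\iota_2)\circ\iota_1$ is a realization of $\A$ in $\A_\RR^{\otimes(r_1+r_2)}\otimes\C$ with background charge $(Q_1,0)$.
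\end{proof}

We recall from \cite{BDG23} that the \textbf{quantum operations} on a conformal net $\cR$ are the extreme points among the compatible, vacuum preserving and M\"obius covariant families of unital completely positive maps $\cR(I)\to\cR(I)$ that fix the Virasoro subnet. Those that fix a subnet $\A$ pointwise form the set $\QuOp(\cR|\A)$.

\begin{thm}\label{orbifold}
Every strongly additive conformal net $\A$ is isomorphic to an irreducible conformal subnet of a completely rational net $\cR$ with the same central charge. Under this identification,
\[
\A=\cR^{\QuOp(\cR|\A)} .
\]
\end{thm}

\begin{proof}
Let $\iota$ be the realization of $\A$ in $\B=\A_\RR^{\otimes r}\otimes\C$ given by Theorem \ref{main}. By Lemma \ref{modular}, the isometry $V$ intertwines the M\"obius actions. Let $x\in\A(I)$ and let $\gamma$ be a M\"obius transformation such that $I$ and $\gamma I$ are bounded. The elements $\iota(\Ad U_\A(\gamma)(x))$ and $\Ad U_\B(\gamma)(\iota(x))$ of $\B(\gamma I)$ agree on the vacuum, so they are equal. Hence the algebras $\iota(\A(I))$ extend by covariance to a conformal subnet of $\B$, and $V$ identifies this subnet with $\A$. Since $Q=0$, it contains the Virasoro subnet of $\B$.

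The net $\A_\RR$ is a subnet of $L\SU(2)_1$ with the same stress-energy tensor \cite{BMT88}, and $L\SU(2)_1$ is completely rational \cite{Xu00}, \cite{KLM01}. So $\cR=(L\SU(2)_1)^{\otimes r}\otimes\C$ is completely rational, and $\Vir_\cR\subset\A\subset\cR$. A subnet containing the Virasoro subnet is irreducible \cite[Proposition 3.7]{Car04}, and an irreducible subnet is the fixed point net of the quantum operations that fix it \cite[Theorem 5.4]{BDG23}.
\end{proof}

\begin{cor}\label{rationalc}
The central charge of a strongly additive conformal net is a rational number.
\end{cor}

\begin{proof}
By Theorem \ref{orbifold}, it suffices to treat a completely rational net $\cR$, for which the argument is known. The fixed point net of $\cR\otimes\cR$ under the flip is completely rational \cite{Lon03}. It has a representation with conformal Hamiltonian $\frac12L_0+\frac c{16}$ \cite{LX04}. So $e^{2\pi ic/16}$ is the statistics phase of one of its sectors \cite{GL96}. These sectors form a modular category \cite{KLM01}, whose statistics phases are roots of unity \cite{Vaf88}.
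\end{proof}

The next statement shows that strong additivity always fails for the reason found in \cite{BS90}.

\begin{cor}\label{dualnet}
The dual net $\A^d$ of a conformal net $\A$ is conformal, hence split. If $\A$ is not strongly additive, then $\A^d\cong\A_\RR\otimes\C$ for a conformal net $\C$, and
\[
T_\A(f)=T_{\A^d}(f)+J(Qf'),\qquad12Q^2=c_\A-c_{\A^d}>0 .
\]
In particular, $\A$ is strongly additive if and only if $c_{\A^d}=c_\A$.
\end{cor}

\begin{proof}
Apply Theorem \ref{goldstone} to the vacuum, and use \eqref{cformula} and \cite{MTW18}. If $\A$ is strongly additive, then $\A^d=\A$.
\end{proof}

\begin{rmk}
For discrete inclusions, the relative quantum operations form a compact hypergroup \cite[Section 6]{BDG23}. Our proof does not show that the inclusion in Theorem \ref{orbifold} can be chosen discrete. Whether every strongly additive net is the orbifold of a completely rational net by a \emph{compact} hypergroup remains open.
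\end{rmk}

\section{Small central charge}

By \cite{FQS85}, the central charges below $1$ are the numbers $1-\frac6{n(n+1)}$, $n\geq2$. The smallest non-zero one is $1/2$. The corresponding nets are classified in \cite{KL04}. Our results transfer this rigidity to the range $1<c<2$.

\begin{prop}\label{belowtwo}
Let $\A$ be a conformal net with $c<2$ which is not completely rational.
\begin{enumerate}
\item[$(1)$] If $\A$ is strongly additive, then it is an irreducible conformal subnet of $\A_\RR\otimes\C$ with $c_\C<1$. In particular, $c=2-\frac6{n(n+1)}$ for some $n\geq2$.
\item[$(2)$] If $\A$ is not strongly additive, then $\A^d\cong\A_\RR\otimes\C$ with $c_\C<c-1$.
\end{enumerate}
\end{prop}

\begin{proof}
In the first case, the construction in Theorem \ref{main} gives $r\geq1$ and $Q=0$, so $r=1$ and $c_\C=c-1$. The proof of Theorem \ref{orbifold} realizes $\A$ as an irreducible subnet of $\A_\RR\otimes\C$. The second statement is contained in Corollary \ref{dualnet}.
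\end{proof}

We conclude with the classification theorem.

\begin{thm}\label{smallc}
Let $\A$ be a conformal net with central charge $1<c<3/2$. Then either $\A$ is completely rational or $\A\cong\Vir_c$. In particular, for irrational $c$ in this range, $\Vir_c$ is the only conformal net with central charge $c$.
\end{thm}

\begin{proof}
Assume that $\A$ is not completely rational. No value in Proposition \ref{belowtwo} (1) lies strictly between $1$ and $3/2$, so $\A$ is not strongly additive. The net $\C$ in Proposition \ref{belowtwo} (2) has central charge less than $1/2$, hence it is trivial. By Corollary \ref{dualnet}, a vacuum preserving unitary identifies the Hilbert space of $\A$ with that of $\A_\RR$, in such a way that
\[
T_\A(f)=T_{\A_\RR}(f)+J(Qf'),\qquad f\in C_c^\infty(\RR),\qquad12Q^2=c-1 .
\]
Using the automorphism $J\mapsto-J$, we may assume $Q>0$.

The net $\Vir_c$ is not strongly additive \cite{BS90}, so the same argument applies to it, with the same $Q$. We obtain a vacuum preserving unitary between the Hilbert spaces of $\Vir_c$ and $\A$ which intertwines the operators $T(f)$, $f\in C_c^\infty(\RR)$. So the vacuum of $\A$ is cyclic for its Virasoro subnet. By the Bisognano--Wichmann theorem and Takesaki's theorem, $\A$ coincides with this subnet. The last statement follows from Corollary \ref{rationalc}.
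\end{proof}

\begin{rmk}
The upper bound cannot be improved. For every $c\geq3/2$, the net $\Vir_{c-1/2}\otimes\Vir_{1/2}$ is neither completely rational nor isomorphic to $\Vir_c$.
\end{rmk}

\end{document}
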